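\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Perfect matchings in hypergraphs of large uniformity\\ and the matching conjecture of Erd\H{o}s}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the minimum $d$-degree that forces a perfect matching in a $k$-uniform hypergraph on $n$ vertices. This threshold was recently found for fixed $k$ and $n\ge n_0(k)$. Here the uniformity is allowed to grow linearly with $n$. We determine the threshold exactly for $1\le d\le 0.3k$ and $n\ge Ck$, where $C$ is an absolute constant. For all $d$ we determine it asymptotically as $n/k\to\infty$, uniformly in $k$ and $d$. As an application, we prove the Erd\H{o}s matching conjecture on hypergraphs without $s$ disjoint edges for all $k$ and all $n\ge (k+1)s-1$, provided that $s$ exceeds an absolute constant.
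\end{abstract}

\section{Introduction}

A \emph{$k$-graph} $H$ on a set $V$ of $n$ vertices is a family of $k$-subsets of $V$, called edges. We write $\nu(H)$ for the largest size of a \emph{matching}, that is, of a set of pairwise disjoint edges. A matching is \emph{perfect} if it covers $V$. A \emph{fractional matching} assigns nonnegative weights to the edges so that the total weight at each vertex is at most 1, and it is perfect if all these totals equal 1. The \emph{minimum $d$-degree} $\delta_d(H)$ is the least number of edges containing a $d$-set of vertices.

Let $m_d^s(k,n)$ be the least $m$ for which $\delta_d(H)\ge m$ implies $\nu(H)\ge s$. When $k$ divides $n$, put $m_d(k,n)=m_d^{n/k}(k,n)$, and let $f_d(k,n)$ be the corresponding threshold for perfect fractional matchings.

Two constructions bound these thresholds from below. Let $n=sk$ and $d\ge1$. The \emph{space construction} consists of the $k$-sets that meet a fixed set of $s-1$ vertices. It has no perfect fractional matching, and its minimum $d$-degree is
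$$g_d(k,n)=\binom{n-d}{k-d}-\binom{n-d-s+1}{k-d}.$$
We note for later use that
\begin{equation}\label{space}
\frac{g_d(k,n)}{\binom{n-d}{k-d}}=1-\prod_{j=0}^{s-2}\Big(1-\frac{k-d}{n-d-j}\Big)=1-e^{-(1-d/k)}+O\Big(\frac1k+\frac1s\Big).
\end{equation}
The \emph{parity construction} consists of the $k$-sets that meet a fixed set $A$ in an odd number of vertices, where $|A|=n/2+O(1)$ and $|A|\not\equiv s \pmod 2$. It has no perfect matching. Exposing the last vertex of a random $k$-set shows that its minimum $d$-degree is $(\frac12+O(\frac1s))\binom{n-d}{k-d}$. H\`an, Person and Schacht \cite{HPS}, and also K\"uhn and Osthus, conjectured that for fixed $k$ and $d$,
\begin{equation}\label{asym}
m_d(k,n)\sim\max\Big\{\frac12,\ 1-\Big(1-\frac1k\Big)^{k-d}\Big\}\binom{n-d}{k-d}.
\end{equation}

Alon, Frankl, Huang, R\"odl, Ruci\'nski and Sudakov \cite{AFHRRS} reduced \eqref{asym} to its fractional version and proved it for $k-d\le4$, using an inequality of Samuels. Ferber and Jain \cite{FJ} related the general case to a conjecture of Feige. That conjecture was proved in 2026 by Fu, Han, Wang, Yan, Zhang and Zhou \cite{Fu} and by Nie and Wei \cite{NW}, building on \cite{VT}, so \eqref{asym} is now a theorem. Han, Lu, Wang and Yuan \cite{HLWY} then found $m_d(k,n)$ exactly for fixed $k$ and large $n$, completing the work of Treglown and Zhao \cite{TZ}. We will use the following part of their result.

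\begin{theorem}[\cite{HLWY}]\label{fixed}
Fix $k\ge3$ and $1\le d\le k-1$ with $(1-1/k)^{k-d}<1/2$. Then $m_d(k,n)=g_d(k,n)+1$ for all sufficiently large $n$ divisible by $k$.
\end{theorem}

These proofs rest on absorbing and on the nibble method, and both need the number $n/k$ of edges in the matching to be very large in terms of $k$. When $k$ is comparable with $n/k$, or much larger, less is known. For $d=1$, the bound of Daykin and H\"aggkvist \cite{DH} asks for a $1-1/k$ fraction of the possible degree, and averaging over all partitions of $V$ asks for a $1-k/n$ fraction. We are not aware of an earlier bound that stays away from 1 as $k$ and $n/k$ grow independently. Our main result gives the exact threshold in a linear range.

\begin{theorem}\label{main}
For every $\eps>0$ there is $C$ with the following property. If $1\le d\le k-1$, $(1-1/k)^{k-d}\le\frac12-\eps$, and $n\ge Ck$ is divisible by $k$, then
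$$m_d(k,n)=f_d(k,n)=\binom{n-d}{k-d}-\binom{n-d-n/k+1}{k-d}+1.$$
\end{theorem}

In particular, a single absolute constant $C$ works for all $1\le d\le0.3k$, and for $d=1$ and all $k\ge3$. Theorem \ref{fixed} enters the proof only for $k$ bounded in terms of $\eps$. For the remaining values of $d$ we obtain the asymptotics.

\begin{cor}\label{uniform}
Formula \eqref{asym} holds as $n/k\to\infty$, uniformly over all $k$ and all $1\le d\le k-1$.
\end{cor}

We turn to $d=0$. Erd\H{o}s \cite{E} conjectured in 1965 that for $n\ge ks$,
$$m_0^s(k,n)=\max\Big\{\binom{ks-1}{k},\ \binom nk-\binom{n-s+1}{k}\Big\}+1 .$$
Frankl \cite{F13} proved this for $n\ge(2k-1)s$. Frankl and Kupavskii \cite{FK} proved it for $n\ge(5k-2)s/3$ and $s$ larger than an absolute constant. Under the stronger assumption $s\ge s_0(k)$, Cao, Liu and Zhang \cite{CLZ} lowered the coefficient of $s$ to $k+1$, and Chi, Sun and Wang \cite{CSW} settled all $n$.\footnote{A proof of the whole conjecture is claimed in \cite{Mi}. The later papers \cite{CLZ,CSW} treat it as open, and so do we.} Theorem \ref{main} gives the coefficient $k+1$ with no relation between $s$ and $k$.

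\begin{theorem}\label{emc}
There is an absolute constant $s_0$ such that for all $k\ge1$, $s\ge s_0$ and $n\ge(k+1)s-1$,
$$m_0^s(k,n)=\binom nk-\binom{n-s+1}{k}+1.$$
\end{theorem}

The formula is false for $n=ks$ and $k\ge2$, so the coefficient $k+1$ is within 1 of the best possible.

To prove Theorem \ref{main}, we cut $V$ into blocks of size about $k/K$, where $K$ is a large constant, and study the $K$-graph formed by the blocks. A random partition does not suffice, because some of its blocks may have very small degree. The main new tool is a lemma which finds partitions avoiding a forbidden family, under a degree condition that does not depend on the size of the blocks. It is proved in Section \ref{sec:part}. In Section \ref{sec:prob} we prove a stability version of Feige's inequality that is uniform in the number of variables. Section \ref{sec:red} combines the two to treat hypergraphs far from the space construction, and Section \ref{sec:ext} treats those close to it. Section \ref{sec:app} contains the proof of Theorem \ref{emc}, and we end with some open problems.

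\section{Partitions avoiding a forbidden family}\label{sec:part}

Random sets are always uniformly distributed subject to the stated conditions, and $(x)_j=x(x-1)\cdots(x-j+1)$. Implied constants are absolute unless we say otherwise.

Let $|V|=n$ and let $f$ be a function on the $b$-subsets of $V$. For $|S|\le b$, let $f(S)$ be the average of $f$ over the $b$-sets containing $S$. For $|W|\ge b$, let $f[W]$ be its average over the $b$-subsets of $W$. Put $\EE f=f(\emptyset)$ and $\Delta(f)=\max_v f(v)$. We identify a family with its indicator function. Thus $H(S)$ is the \emph{normalized degree} of $S$ in $H$.

We use the standard orthogonal decomposition $f=\sum_j f_j$ into \emph{levels}, for $b\le n/2$ (see, e.g., \cite{FM}). Here $f_j(B)=\sum_{S\subseteq B,\,|S|=j}c_S$, where $\sum_{S\supset R}c_S=0$ for every $(j-1)$-set $R$, and
\begin{equation}\label{norm}
\|f_j\|_2^2=\frac{(b)_j(n-b)_j}{(n)_{2j}}\sum_{|S|=j}c_S^2 .
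\end{equation}
Passing from $f$ to $f(\cdot)$ on $a$-sets, or to $f[\cdot]$ on $w$-sets, preserves the levels. It multiplies the squared norm of level $j$ by at most $(a/b)^j$, respectively $(b/w)^j$. We call this the \emph{contraction property}. Taking $a=1$ gives, for $0\le f\le1$,
\begin{equation}\label{lev1}
\sum_v\big(f(v)-\EE f\big)^2\le\frac nb\,\EE f .
\end{equation}
The first coefficients are given by
\begin{equation}\label{coef}
f(v)=\EE f+\frac{n-b}{n-1}c_v,\qquad f(uv)=\EE f+\frac{n-b}{n-2}(c_u+c_v)+\frac{(n-b)_2}{(n-2)_2}c_{uv}.
\end{equation}
If $0\le f\le1$ and $2\le b\le n/4$, it follows that
\begin{equation}\label{bounds}
|c_v|\le2\Delta(f),\qquad |c_{uv}|=O(1),\qquad \frac bn\sum_v c_{uv}^2=O(1)\quad\text{for every }u.
\end{equation}
For the last bound, \eqref{coef} gives $|c_{uv}|=O(|f(uv)-f(u)|+|c_v|+1/n)$, and we apply \eqref{lev1} to $f$ and to the link $B\mapsto f(B\cup\{u\})$.

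The next lemma uses Hoeffding's comparison of sampling with and without replacement \cite{Ho}. Our use of fourth moments for families with small degrees is in the spirit of the global hypercontractivity of Keevash, Lifshitz, Long and Minzer \cite{KLLM}.

\begin{lemma}\label{fourth}
Let $W$ be a random $w$-subset of $V$, and let all coefficients below have absolute value at most $M$.
\begin{enumerate}
\item[(i)] If $Q=\sum_{v\in W}c_v$ and $\sigma^2=\frac wn\sum_vc_v^2$, then $\EE(Q-\EE Q)^4=O(\sigma^4+M^2\sigma^2)$.
\item[(ii)] Let $Q=\sum_{\{u,v\}\subseteq W}c_{uv}$, where $\sum_vc_{uv}=0$ for every $u$. Put $\sigma^2=(\frac wn)^2\sum_{\{u,v\}}c_{uv}^2$ and $R=\max_u\frac wn\sum_vc_{uv}^2$. Then $\EE Q^4=O(\sigma^2(\sigma^2+R+M^2))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $x_1,\dots,x_w\in V$ independently, and let $W$ be a random $w$-set containing them. Put $c_{uu}=0$. By symmetry, $\EE(\sum_ic_{x_i}\mid W)=Q$ in (i), and $\EE(\sum_{i<j}c_{x_ix_j}\mid W)=(1-\frac1n)Q$ in (ii). By Jensen's inequality it suffices to bound the moments of these two sums. For (i) this is immediate from independence.

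In (ii), a term in the expansion of the fourth power has mean zero unless its four pairs of indices form a multigraph with no vertex of degree one. Quadruple edges contribute $O(M^2\sigma^2)$. Two double edges contribute $O(\sigma^4)$ if they are disjoint and $O(R\sigma^2)$ otherwise. Triangles with a double edge contribute $O(R\sigma^2)$, since $2|c_{xz}c_{yz}|\le c_{xz}^2+c_{yz}^2$. Four-cycles contribute $O(\sigma^4)$ by the Cauchy--Schwarz inequality.
\end{proof}

The following inequality is due to Carlen, Lieb and Loss \cite{CLL} for singletons; see \cite{BCLM} for sets. We include a short proof.

\begin{lemma}\label{holder}
If $B_1,\dots,B_N$ are random disjoint subsets of $V$ of prescribed sizes and $f_1,\dots,f_N\ge0$, then $\EE\prod_if_i(B_i)\le\prod_i\|f_i\|_2$.
\end{lemma}

\begin{proof}
We may assume that the sets are nonempty and partition $V$, and that $N\ge2$. Use induction on $n$. Fix a vertex $v$, and put $p_i=|B_i|/n$, $y_i^2=\EE(f_i^2\mid v\in B_i)$ and $z_i^2=\EE(f_i^2\mid v\notin B_i)$. Conditioning on the set that contains $v$, we see that it suffices to prove
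$$\sum_jp_jy_j\prod_{i\ne j}z_i\le\prod_i\big(p_iy_i^2+(1-p_i)z_i^2\big)^{1/2}$$
for nonnegative numbers with $\sum p_i=1$. This is an equality for one index. Otherwise put $a=y_1z_2$ and $a'=y_2z_1$, and replace the first two indices by a single one with $p=p_1+p_2$, $y=(p_1a+p_2a')/p$ and $z=z_1z_2$. The left side does not change. Since $y_1^2y_2^2+z^2\ge2aa'$, the product of the two old brackets is at least
$$p_1a^2+p_2a'^2-p_1p_2(a-a')^2+(1-p)z^2.$$
The new bracket equals this expression with $p_1p_2/p$ in place of $p_1p_2$. So the right side does not increase, and we may repeat.
\end{proof}

Let the $B_i$ have equal sizes and let $0\le g\le1$. Lemma \ref{holder} and Hoeffding's lemma give $\EE\exp(\tau\sum_i(g(B_i)-\EE g))\le e^{N\tau^2/4}$ for all real $\tau$. Hence
\begin{equation}\label{conc}
\PP\Big(\Big|\frac1N\sum_ig(B_i)-\EE g\Big|\ge x\Big)\le2e^{-x^2N}.
\end{equation}
A similar bound was proved by Frankl and Kupavskii \cite{FK}. By convexity of the exponential, \eqref{conc} also holds for an average of several such means, even if they are dependent.

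We come to the main lemma of this section. Its constants do not depend on the sizes of the sets.

\begin{lemma}\label{partition}
There are absolute constants $\eta,c,C_0>0$ with the following property. Let $B_1,\dots,B_N$ be random disjoint subsets of $V$ whose prescribed sizes are at least $2$ and within a factor $2$ of each other. Let $\cB_i$ be a family of $|B_i|$-sets with $\EE\cB_i\le\beta$ and $\Delta(\cB_i)\le\Delta$. Let $q$ be a positive integer with $\Delta+q\beta\le\eta$. Denote by $\cW$ the family of sets $W$ of size $\sum|B_i|$ for which
$$\PP\Big(B_i\notin\cB_i\text{ for all }i\ \Big|\ \bigcup_iB_i=W\Big)<4^{-\lceil N/q\rceil}.$$
Then
$$\EE\cW\le C_0q\beta\lceil N/q\rceil^{-c}\qquad\text{and}\qquad\Delta(\cW)\le C_0(\Delta+q\beta).$$
In particular, if $\sum|B_i|=n$, then all the $\cB_i$ are avoided with probability at least $4^{-\lceil N/q\rceil}$.
\end{lemma}

\begin{proof}
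Let $t$ be a large absolute constant, and let $\eta$ be small in terms of $t$. The implied constants below do not depend on $t$. Define $h$ by $t^h\le\lceil N/q\rceil<t^{h+1}$. Split the indices $1,\dots,N$ as evenly as possible into $t^h$ groups, each of at most $qt$ indices. Place the groups at the bottom of a complete $t$-ary tree of height $h$, so that they have height $0$, and regard the indices in a group as its children.

The \emph{size} of a node is the sum of $|B_i|$ over the indices below it. Nodes of the same height have sizes within a factor $4$ of each other. We attach a forbidden family to every node, starting with $\cB_i$ for the index $i$. Suppose a node has size $w$ and its children have forbidden families $f^1,f^2,\dots$. A $w$-set $W$ is forbidden at this node if
$$X(W):=\sum_if^i[W]>\tfrac12 .$$
If $W$ is not forbidden, then a random splitting of $W$ among the children avoids all their forbidden families with probability at least $1/2$. The $t$-ary tree has at most $2t^h$ nodes. So every member of $\cW$ is forbidden at the root.

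Put $\beta_j=2qt\beta4^{-j}$ and $\Delta_0=2\Delta+16qt^2\beta$. We show by induction that a forbidden family at height $j$ has density at most $\beta_j$ and normalized vertex degrees at most $\Delta_0$. This implies the two bounds, and the last assertion follows once $C_0\eta<1$.

Consider a node of size $w$, let $W$ be a random $w$-set, and let the children have sizes $\rho_iw$. For $v\in W$ we have
\begin{equation}\label{split}
X(W)=\sum_i\rho_i\,\dot f^i[W-v]+\sum_i(1-\rho_i)\,\ddot f^i[W-v],
\end{equation}
where $\dot f^i$ is the link of $v$ in $f^i$ and $\ddot f^i$ is the restriction of $f^i$ to $V-v$. Since $w\le n$, we have $(1-\rho_i)\EE\ddot f^i\le\EE f^i$. At height $0$ this gives $\EE X\le qt\beta$ and $\EE(X\mid v\in W)\le\Delta+qt\beta$, and Markov's inequality proves the claim.

Now let the node have height $j+1$, so that $1/(4t)\le\rho_i\le4/t$. Condition on $v\in W$. By the contraction property, the first sum in \eqref{split} is a convex combination of variables with second moment at most $\Delta_0(\Delta_0+4/t)$. The second sum has mean at most $t\beta_j\le\Delta_0/8$. One of the sums must exceed $1/4$ for $W$ to be forbidden, and so
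$$\PP(X>\tfrac12\mid v\in W)\le16\Delta_0(\Delta_0+4/t)+\Delta_0/2\le\Delta_0 .$$

It remains to bound the density. Fix a child, with family $f$ and size $b=\rho w$, and consider $f[W]/\rho$. Its first two nonconstant levels are
$$Y_1=\sum_{v\in W}c_v\qquad\text{and}\qquad Y_2=\frac{b-1}{w-1}\sum_{\{u,v\}\subseteq W}c_{uv}.$$
Let $Y_3$ be the sum of the higher levels. By \eqref{norm} and \eqref{bounds}, Lemma \ref{fourth} applies to $Y_1$ with $\sigma^2=O(t\beta_j)$ and $M=2\Delta_0$. It applies to $Y_2$ with $\sigma^2=O(\beta_j)$ and $R,M=O(1/t)$. For $Y_3$ we use the contraction property. Thus
$$\EE Y_1^4=O(t^2\beta_j^2+t\Delta_0^2\beta_j),\qquad \EE Y_2^4=O(\beta_j^2+\beta_j/t),\qquad \EE Y_3^2\le\rho\beta_j=O(\beta_j/t).$$
The variable $X$ is a convex combination of the variables $f^i[W]/\rho_i$, so its three corresponding parts obey the same bounds. Also $\EE X\le t\beta_j\le1/8$. If $X>1/2$, one of the three parts exceeds $1/8$. Therefore
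$$\PP(X>\tfrac12)=O\big(\beta_j(1/t+t^2\Delta_0)\big)\le\beta_j/4,$$
by the choice of $t$ and $\eta$.
\end{proof}

\section{Stability for small deviations}\label{sec:prob}

In this section all variables $X_i$ are independent and nonnegative, take finitely many values, and satisfy $\PP(X_i=0)>0$.

Part (i) of the next lemma follows from the proof of Feige's inequality by Milojevi\'c and Sudakov \cite{MS}. That proof goes back to Ling's solution of Samuels' conjecture \cite{Ling} and to Han's simplification of it (see \cite{HN}), and it works with the same conditional mean $\lambda$. We deform all the variables continuously instead of removing them one at a time. This yields part (ii), which is what we need.

\begin{lemma}\label{feige}
Let $\EE X_i\le\mu$ for all $i$, and let $U=1-\sum_iX_i$. Suppose that $\delta:=\EE U\ge\mu>0$ and $p:=\PP(U>0)<1$. Put $\lambda=\EE(U\mid U>0)$, so that $\delta<\lambda\le1$, and put $\ell=(\lambda-\delta)/(\lambda-\mu)$.
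\begin{enumerate}
\item[(i)] We have $p\ge e^{-\ell}$.
\item[(ii)] Suppose that $\ell\to\Lambda>0$ and $p\to e^{-\Lambda}$ along a sequence of such systems. Then $\mu/\lambda\to0$, we have $\sum_i\PP(X_i>x\lambda)\to\Lambda$ for every fixed $0<x<1$, and
$$\PP\big(U\le2\lambda/3\text{ and }\max_iX_i\le\lambda/2\big)\to0 .$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X\ge0$ have mean $m\le\mu$, and let $u$ be real. Put $\pi=\PP(X<u)$ and
$$a=\EE(m-X;\,X<u)=\EE(X-m;\,X\ge u)\ge\max\{0,(1-\pi)(u-m)\}.$$
The covariance $\Gamma=\EE[(u-X)_+(m-X)]$ is at most $\Var X$, because $x\mapsto(u-x)_+$ is 1-Lipschitz. It is also at most $m\EE(u-X)_+=m(\pi(u-m)+a)$, because $X\ge0$. Averaging these bounds with weights $\pi$ and $1-\pi$ gives $\Gamma\le\pi\Var X+\mu a$. Apply this to $X_i$ with $u=U+X_i$, take expectations, and sum over $i$. We obtain
$$\EE[U_+(U-\delta)]\le p\Var U+\mu p(\lambda-\delta).$$
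With $v=\Var(U\mid U>0)$, this reads
\begin{equation}\label{key}
\Var U-v\ge(\lambda-\mu)(\lambda-\delta).
\end{equation}

For $\tau\ge0$, change the probability measure by a density proportional to $e^{\tau U}$. The $X_i$ stay independent and their means do not increase, so \eqref{key} holds for every $\tau$. Regard $p,\delta,\lambda,\ell$ as functions of $\tau$. Then $(\log p)'=\lambda-\delta$, $\delta'=\Var U$ and $\lambda'=v$. Hence $\Phi=\log p+\ell$ satisfies
\begin{equation}\label{phi}
\Phi'=\lambda-\delta+\frac{v-\Var U}{\lambda-\mu}-\frac{\ell\lambda'}{\lambda-\mu}\le-\ell\,\big(\log(\lambda-\mu)\big)'\le0 .
\end{equation}
As $\tau\to\infty$ the measure concentrates on $U=1$, so $\Phi\to0$. Thus $0\le\Phi(\tau)\le\Phi(0)$, which proves (i).

In (ii) we have $\Phi_0:=\Phi(0)\to0$. Let $\kappa=\lambda(0)-\mu$ and use the time parameter $x=\kappa\tau$. Put $y=-\log p$ and $r=(\lambda-\mu)/\kappa$. The function $r$ is nondecreasing, $r(0)=1$, and
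$$y\le\ell\le y+\Phi_0,\qquad \frac{dy}{dx}=-\ell r,\qquad \int_0^x\ell\,d\log r\le\Phi_0,$$
the last by \eqref{phi}. Fix a bounded interval $[0,x_0]$. As long as $r\le2$, the first two relations give $\ell\ge y(0)e^{-2x_0}-\Phi_0$, and then the third gives $\log r=o(1)$. By continuity, $r\to1$ uniformly on the whole interval. It follows that $y$ and $\ell$ converge uniformly to $\Lambda e^{-x}$.

Let $\Xi=(\lambda(0)-U)/\kappa$. In the original measure,
$$\frac d{dx}\log\EE e^{-x\Xi}=\frac{\delta-\lambda(0)}{\kappa}=r-1-\ell r\to-\Lambda e^{-x}.$$
So $\EE e^{-x\Xi}\to\exp(\Lambda(e^{-x}-1))$ for all $x\ge0$. Therefore $\Xi$ converges in distribution to a Poisson variable with mean $\Lambda$. (Apply the continuity theorem for moment generating functions to the laws tilted by $e^{-\Xi}$.)

From now on $\tau=0$. The event $U>0$ is the event $\Xi<\lambda/(\lambda-\mu)$. If $\mu/\lambda$ stayed bounded away from $0$ along a subsequence, we would have $\liminf p\ge(1+\Lambda)e^{-\Lambda}$ along it. Hence $\mu/\lambda\to0$. The variables $X_i/\lambda$ thus form an infinitesimal array whose row sums, after a shift, converge to the Poisson law. By the classical criterion for convergence of such arrays \cite[\S25]{GK}, the sums of the tails converge to the tail of the limiting L\'evy measure at its points of continuity. That is, $\sum_i\PP(X_i>x\lambda)\to\Lambda$ for $0<x<1$.

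Consequently both events $\{U>2\lambda/3\}$ and $\{\max X_i\le\lambda/2\}$ have probability $e^{-\Lambda}+o(1)$. Moreover, by independence,
$$\PP(U>2\lambda/3,\ \max X_i>\lambda/2)\le\sum_i\PP(X_i>\lambda/2)\,\PP(U+X_i>7\lambda/6).$$
This tends to $0$, since $\PP(U>13\lambda/12)\to0$ and $\max_i\PP(X_i>\lambda/12)\to0$. So the two events differ by a set of probability $o(1)$.
\end{proof}

\begin{lemma}\label{structure}
Consider a sequence of systems $X_1,\dots,X_K$ with $\sum_i\EE X_i\le1$, where $K\to\infty$. Let $1\le D\le K/2$ and $1-D/K\to\Lambda$. Suppose that $\PP(\sum_{i\in J}X_i<1)\le e^{-\Lambda}+o(1)$ uniformly over all sets $J$ of $K-D$ indices. Then there are $x_i\in(0,\infty]$ such that the numbers $p_i=\PP(X_i>x_i)$ satisfy $\max p_i\to0$ and $\limsup\sum p_i\le1$, and
$$\PP\Big(\sum_{i=1}^KX_i\ge1\text{ and }X_i\le x_i\text{ for all }i\Big)\to0 .$$
\end{lemma}

\begin{proof}
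Order the means so that $\mu_1\ge\dots\ge\mu_K$. Suppose that a set $J$ of $K-D$ indices, with $m=\sum_{J}\mu_i$, and a number $\mu$ satisfy
\begin{equation}\label{adm}
\max_{i\in J}\mu_i\le\mu\le1-m,\qquad \frac m{1-\mu}\le\Lambda+o(1).
\end{equation}
Apply Lemma \ref{feige} to the variables in $J$. As $\lambda\le1$, we have $\ell=1-\frac{\delta-\mu}{\lambda-\mu}\le\frac m{1-\mu}$. Part (i) and our hypothesis force $\ell\to\Lambda$ and $p\to e^{-\Lambda}$. So the conclusions of part (ii) hold, and $\delta/\lambda\to1-\Lambda$.

The choice $J=\{D+1,\dots,K\}$, $\mu=\mu_D$ satisfies \eqref{adm}, since $1-m\ge D\mu$ and
$$\frac m{1-\mu}\le\frac m{m+(D-1)\mu}\le\frac{K-D}{K-1}.$$
If $\Lambda=1$, then $\sum_{i\le D}\mu_i\le\delta=o(\lambda)$, so $\PP(\sum_{i\le D}X_i>2\lambda/3)\to0$. We take $x_i=\lambda/2$ for $i\in J$ and $x_i=\infty$ otherwise, and we are done by Lemma \ref{feige}(ii).

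Let $\Lambda<1$. The ordering gives $\delta\ge D/K$, so $\lambda\to1$ and $\delta\to1-\Lambda$. Then $\mu_D\ge m/(K-D)=(1-o(1))/K$, and hence $\mu_1\le\delta-(D-1)\mu_D=o(1)$. The set $J'=\{1,\dots,K-D\}$ has total mean at most $\frac{K-D}D\delta=\Lambda+o(1)$. So it satisfies \eqref{adm} with $\mu=\mu_1$, and its conditional mean $\lambda$ also tends to $1$.

Take all $x_i=1/2$, so that $\max p_i\le2\mu_1\to0$. Since $J\cup J'$ contains every index, Lemma \ref{feige}(ii) shows that $\sum_i\PP(1/4<X_i\le x)\to0$ for each fixed $x<1$. By Markov's inequality $\sum p_i\le1/x+o(1)$, and so $\limsup\sum p_i\le1$. Finally, outside an event of probability $o(1)$, if all $X_i\le1/2$ then all $X_i\le1/4$, and the sums over $J$ and over $J'$ are both at most $1/3+o(1)$.
\end{proof}

\section{Reducing the uniformity}\label{sec:red}

In a $K$-partite $K$-graph $G$, a \emph{partial transversal} is a set with at most one vertex in each part. Its normalized degree is the proportion of edges among the full transversals containing it. We need an absorbing lemma of Lo and Markstr\"om and a form of the Frankl--R\"odl--Pippenger theorem due to Kahn.

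\begin{lemma}[{\cite[Lemma 4.2]{LM}}]\label{absorb}
Let $1\le D<K$, $0<\gamma<1/(10K^3)$ and $\gamma'=\gamma^{2K-1}/20$, and let $s$ be sufficiently large. Let $G$ be a $K$-partite $K$-graph with parts of size $s$, in which all partial transversals of size $D$ have normalized degree at least $1/2+\gamma$. Then $G$ has a matching $M$ of size at most $(K-1)\gamma^Ks$ with the following property. If $W$ is disjoint from $V(M)$ and has the same number, at most $\gamma's$, of vertices in each part, then $G[V(M)\cup W]$ has a perfect matching.
\end{lemma}

\begin{lemma}[\cite{Kahn}]\label{nibble}
For all $K$ and $\xi>0$ there is $\tau>0$ with the following property. If $x$ is a fractional matching in a $K$-graph $G$ and $\sum_{e\ni u,v}x(e)\le\tau$ for all $u\ne v$, then $\nu(G)\ge(1-\xi)\sum_ex(e)$.
\end{lemma}

In the next proposition it is essential that $\eps$ does not depend on $K$. The passage from a fractional cover to random variables follows \cite{AFHRRS,FJ}.

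\begin{prop}\label{partite}
For every $\theta>0$ there is $\eps>0$ such that the following holds for every $K\ge1/\eps$ and all $s$ sufficiently large in terms of $K$ and $\theta$. Let $1\le D\le K/2$. Let $G$ be a $K$-partite $K$-graph with parts of size $s$, in which all partial transversals of size $D$ have normalized degree at least
$$\max\big\{\tfrac12+\theta,\ 1-e^{-(1-D/K)}-\eps\big\}.$$
Then $G$ has a perfect matching, or at least $(1-\theta)s$ of its vertices have normalized degree at least $1-\theta$.
\end{prop}

\begin{proof}
Otherwise there is a sequence of counterexamples with $\eps\to0$, $K\to\infty$, $1-D/K\to\Lambda\in[\frac12,1]$, and $s$ as large as we wish in terms of $K$ and $\eps$.

Take $M$ from Lemma \ref{absorb} with $\gamma<\min\{\theta,\eps/(10K^3)\}$. Let $G'=G-V(M)$ have parts of size $s'$. Normalized degrees in $G$ and in $G'$ differ by at most $\eps$. Put $\xi=\gamma'/8$ and $A=1/(\eps\xi^{K+1})$. Since $G$ has no perfect matching, $\nu(G')\le(1-8\xi)s'$.

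A fractional matching of $G'$ with all weights at most $A/s'^{K-1}$ puts weight at most $A/s'$ on each pair. By Lemma \ref{nibble}, its total weight is at most $(1-4\xi)s'$. Linear programming duality now gives vertex weights $w\ge0$ with
$$\sum_vw(v)+\frac A{s'^{K-1}}\sum_{e\in G'}\Big(1-\sum_{v\in e}w(v)\Big)_+\le(1-4\xi)s'.$$
Thus all but $\eps\xi^Ks'^K$ edges have weight at least $1-\xi$. Let $a_i$ be the $\lceil\xi s'\rceil$-th smallest weight in part $i$, and let $a=\sum a_i$. Then $(1-\xi)s'a\le\sum w(v)$, so $a\le1$. In each part $i$, raise all smaller weights to $a_i$. The total weight is now at most $(1-3\xi)s'$, and in particular $a\le1-3\xi$.

Let $F=(v_1,\dots,v_K)$ be a random transversal of $G'$, and put $X_i=(w(v_i)-a_i)/(1-\xi-a)$. Then $X_i\ge0$, $\PP(X_i=0)\ge\xi$ and $\sum\EE X_i\le1$, while
$$\PP\Big(F\in G'\text{ and }\sum_iX_i<1\Big)\le\eps\xi^K.$$
Given a set $J$ of $K-D$ indices, condition on $X_i=0$ for all $i\notin J$. This event has probability at least $\xi^K$, so the degree condition yields $\PP(\sum_JX_i<1)\le e^{-(1-D/K)}+3\eps$. Hence Lemma \ref{structure} applies. Let $Z$ consist of the vertices, in each part $i$, at which $X_i>x_i$, and let $N=|F\cap Z|$. Along a subsequence, $|Z|/s'=\sum p_i\to z\le1$. Then $N$ converges to a Poisson variable with mean $z$, and $\PP(F\in G',N=0)\to0$.

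Choose $D$ parts at random, independently of $F$. Let $\cE$ be the event that $F$ avoids $Z$ in these parts. The degree condition gives $\PP(F\notin G'\mid\cE)\le e^{-\Lambda}+o(1)$. Also $\PP(\cE\mid F)=\binom{K-N}D/\binom KD$, which tends to $\Lambda^N$ for each fixed $N$. So $\PP(\cE)\to e^{-z(1-\Lambda)}$. Separating the term $N=0$ in $\PP(\cE,F\notin G')$, we get
$$e^{-z}+\EE(\Lambda^N;\ N\ge1,\ F\notin G')\le e^{-z}e^{-\Lambda(1-z)}+o(1).$$
Therefore $z=1$ and the expectation tends to $0$. Since $\Lambda\ge1/2$ and $\EE N^2$ is bounded, $\EE(N;F\notin G')\to0$. But $s'\,\EE(N;F\notin G')$ is the sum, over the vertices of $Z$, of one minus the normalized degree. So $(1-o(1))s$ vertices of $G$ have normalized degree $1-o(1)$, a contradiction.
\end{proof}

\begin{prop}\label{far}
For every $\theta>0$ the following holds when $k$ and $s$ are both sufficiently large in terms of $\theta$ alone. Let $n=sk$, $1\le d\le k/2$ and $e^{-(1-d/k)}\le\frac12-\theta$. Let $H$ be a $k$-graph on $n$ vertices with $\delta_d(H)\ge g_d(k,n)$. Then $H$ has a perfect matching, or at least $(1-\theta)s$ vertices $v$ satisfy $H(v)\ge1-\theta$.
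\end{prop}

\begin{proof}
Let $\eps_0$ be given by Proposition \ref{partite} for $\theta/4$, and put $\eps=\min\{\eps_0,\theta\}/4$. Take $K$ large in terms of $\eps$, and then $k$ and $s$ large in terms of $K$. In this proof, implied constants may depend on $\eps$. Write $k=b_1+\dots+b_K$ with each $b_i\in\{\lfloor k/K\rfloor,\lceil k/K\rceil\}$.

Let $b$ be one of these sizes. Call a $b$-set $B$ \emph{bad} if $|H(B)-H(v)|>\eps$ for every $v\in B$, and let $\cB$ be the family of bad sets. We claim that
\begin{equation}\label{badblocks}
\Delta(\cB)=O(K^{-1}),\qquad \EE\cB=O(K^{-6/5}).
\end{equation}
For a random $b$-set $B$ containing $v$, the variable $H(B)$ has mean $H(v)$ and variance at most $(b-1)/(k-1)$, by the contraction property. This gives the first bound.

For the second, let $B$ be a random $b$-set and write $H(B)=\EE H+\sum_{v\in B}c_v+R(B)$, where $R$ is the sum of the levels above the first. The contraction property and \eqref{norm} give $\EE R^2=O(K^{-2})$ and $\frac bn\sum c_v^2=O(K^{-1})$. By \eqref{coef}, $c_v=H(v)-\EE H+O(K^{-1})$. Call $v$ \emph{large} if $|c_v|>K^{-1/10}$, and \emph{small} otherwise. The expected number of large vertices in $B$ is $O(K^{-4/5})$, so two of them occur with probability $O(K^{-8/5})$. Since $\sum_vc_v=0$, the sum of $c_v$ over the small vertices of $B$ has mean $O(K^{-9/10})$. By Lemma \ref{fourth}(i), its fourth central moment is $O(K^{-6/5})$. So with probability $1-O(K^{-6/5})$, this sum and $R(B)$ are both at most $\eps/3$ in absolute value, and $B$ has at most one large vertex. Then $|H(B)-H(v)|\le\eps$, where $v$ is the large vertex if there is one, and any vertex of $B$ otherwise. This proves \eqref{badblocks}.

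Partition $V$ at random into $sK$ blocks, with $s$ blocks of size $b_i$ for each $i$. These $s$ blocks form the $i$-th part of a $K$-partite $K$-graph $G$, whose edges are the transversals with union in $H$. By \eqref{badblocks} and Lemma \ref{partition} with $q=\lceil K^{11/10}\rceil$, no block is bad with probability at least $4^{-1-sK^{-1/10}}$.

Next, fix the positions of a partial transversal of fewer than $K$ blocks, and condition on these blocks. Let $S$ be their union. Using cyclic shifts, split the completions of this partial transversal into classes of $s$ pairwise disjoint ones. Each class gives $s$ random disjoint $(k-|S|)$-subsets of $V\setminus S$. By \eqref{conc} and the remark after it, the normalized degree of the partial transversal differs from $H(S)$ by at least $\eps$ with probability at most $2e^{-\eps^2s}$. Since
$$2(s+1)^Ke^{-\eps^2s}<4^{-1-sK^{-1/10}},$$
there is a partition with no bad block in which all these differences are less than $\eps$. Fix such a partition.

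Let $D=\max\{1,\lfloor d/\lceil k/K\rceil\rfloor\}$. Then $D\le K/2$ and $|D/K-d/k|\le2/K$. By \eqref{space} and averaging, every set $S$ of at most $d$ vertices has $H(S)\ge1-e^{-(1-d/k)}-\eps$. A union of $D$ blocks either has at most $d$ vertices or is a single block, which is not bad. In both cases its normalized degree in $G$ is at least
$$1-e^{-(1-d/k)}-3\eps\ge\max\big\{\tfrac12+\tfrac\theta4,\ 1-e^{-(1-D/K)}-\eps_0\big\}.$$
Apply Proposition \ref{partite}. A perfect matching of $G$ gives one of $H$. Otherwise $(1-\theta/4)s$ blocks have normalized degree at least $1-\theta/4$. None of them is bad, so each contains a vertex with $H(v)\ge1-\theta/4-2\eps\ge1-\theta$.
\end{proof}

\section{Constructing perfect matchings near the space construction}\label{sec:ext}

As in \cite{HLWY}, the degree condition lets us compare the edges missing from the space construction with the edges added to it. In our range of parameters the added edges cannot be chosen greedily, since deleting a single edge may destroy almost all others. We use Lemma \ref{partition} instead.

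\begin{prop}\label{near}
There is an absolute constant $\theta>0$ such that the following holds when $k$ and $s$ exceed an absolute constant. Let $n=sk$ and $1\le d\le k/2$. Let $H$ be a $k$-graph on $n$ vertices with $\delta_d(H)>g_d(k,n)$, in which at least $(1-\theta)s$ vertices satisfy $H(v)\ge1-\theta$. Then $H$ has a perfect matching.
\end{prop}

\begin{proof}
Choose constants so that $1/k,1/s\ll\theta\ll1/q\ll\zeta\ll1$, with $q$ an integer. Implied constants do not depend on them. For $L\subseteq V$ and $Y=V\setminus L$, let $\alpha_L$ be the family of edges contained in $Y$. For a $(k-1)$-subset $B$ of $Y$, let $\phi_L(B)$ be the proportion of $z\in L$ with $B\cup\{z\}\notin H$. Averages of $\alpha_L$ and $\phi_L$ are taken inside $Y$.

\medskip\noindent\emph{Step 1: the degree condition.}
Let $|L|=s-m$ with $1\le m\le s/2$, and put $y=|Y|$. Count the non-edges that contain a given $d$-set $S\subseteq Y$ and have at most one vertex in $L$:
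$$(1-\alpha_L(S))\binom{y-d}{k-d}+|L|\,\phi_L(S)\binom{y-d}{k-d-1}<\binom{y-d-(m-1)}{k-d}.$$
Divide by $\binom{y-d}{k-d}$. The coefficient of $\phi_L(S)$ becomes $|L|(k-d)/(y-k+1)\ge1/4$. The right side becomes at most $(1-\frac1{2s})^{m-1}\le1-\frac{m-1}{4s}$. By averaging,
\begin{equation}\label{compare}
4\alpha_L(S)>\phi_L(S)+\frac{m-1}s\qquad\text{for all }S\subseteq Y\text{ with }|S|\le1 .
\end{equation}

\medskip\noindent\emph{Step 2: choosing the set $L$.}
Let $Z$ be a set of $\lceil(1-\theta)s\rceil<s$ vertices with $H(v)\ge1-\theta$. We will use the following fact for $j=0,1$. A random $k$-set through a given vertex has exactly $j$ further vertices in a given set of size between $(1-\theta)s$ and $s$ with probability at least $1/4$. Indeed, this probability is close to $1/e$. In particular, each $z\in Z$ fails to form an edge with at most a $4\theta$ fraction of the $(k-1)$-subsets of $V\setminus Z$. So $\EE\phi_Z\le4\theta$.

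Call $v\notin Z$ \emph{useful} if $\alpha_Z(v)\ge\zeta$, and \emph{dangerous} if $\phi_Z(v)\ge4\zeta$. By \eqref{compare}, every dangerous vertex is useful. By \eqref{lev1}, there are at most $\theta s/\zeta^2\le\sqrt\theta s$ dangerous vertices.

If there are at least $s-|Z|$ useful vertices, choose a set $T$ of useful vertices that contains all dangerous ones and has $s-|Z|\le|T|\le\sqrt\theta s$. Extend $T$ to a set $L$ of size $s$ by vertices of $Z$. Otherwise let $T$ be the set of all useful vertices, and let $L=Z\cup T$. In both cases put $N=|L|=s-m$, so that $0\le m\le\theta s$. Write $Y=V\setminus L$, $\alpha=\alpha_L$, $\phi=\phi_L$ and $a=\EE\alpha$.

We have $|L\triangle Z|\le2\sqrt\theta s$. So replacing $Z$ by $L$ changes the distribution of each random choice above by $O(\sqrt\theta)$ in total variation. Also, a vertex $v\in Z\setminus L$ has $\phi(v)\le4\theta$, by the fact with $j=1$. We obtain the following.
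\begin{enumerate}
\item[(a)] A vertex $z\in L$ forms an edge with a random $(k-1)$-subset of $Y$ with probability $1-O(\sqrt\theta)$ if $z\in Z$, and with probability at least $\zeta/2$ if $z\in T$.
\item[(b)] The family $\cB=\{B:\phi(B)>1/2\}$ has $\EE\cB\le2\EE\phi=O(\sqrt\theta)$ and $\Delta(\cB)\le10\zeta$.
\item[(c)] If $m\ge1$, then $a\le\Delta(\alpha)\le2\zeta$. Moreover, by \eqref{compare}, $4a>\EE\phi+(m-1)/s$, and so $\EE\cB<8a$.
\end{enumerate}

\medskip\noindent\emph{Step 3: reduction to a random partition.}
Partition $Y$ at random into $k$-sets $A_1,\dots,A_m$ and $(k-1)$-sets $B_1,\dots,B_N$. Let $\cG$ be the event that all $A_j$ are edges and no $B_i$ lies in $\cB$. Join $z\in L$ to $B_i$ if $B_i\cup\{z\}\in H$. Call $z$ \emph{poor} if it has fewer than $N/2$ neighbors (for $z\in Z$), or fewer than $\zeta N/4$ neighbors (for $z\in T$).

If $\cG$ holds and no vertex is poor, then this bipartite graph satisfies Hall's condition. Indeed, a subset of $L$ with more than $N/2$ vertices has every $B_i$ as a neighbor. A subset with at most $N/2$ vertices that meets $Z$ has at least $N/2$ neighbors. A nonempty subset of $T$ has at least $\zeta N/4\ge|T|$ neighbors. Together with the $A_j$, we then get a perfect matching of $H$.

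It thus suffices to show that $\PP(\cG)>\PP(\text{some vertex is poor})$. By (a) and \eqref{conc}, the latter probability is at most $2se^{-\zeta^2N/16}<e^{-3s/q}$. By (b), Lemma \ref{partition} applies to any collection of the sets $B_i$, with the family $\cB$ and our $q$.

If $m=0$, the lemma gives $\PP(\cG)\ge4^{-\lceil s/q\rceil}\ge e^{-3s/q}$, and we are done.

If $m=1$, let $\cW$ be the family that the lemma gives for $B_1,\dots,B_N$. By (c), $\EE\cW\le8C_0qa\lceil N/q\rceil^{-c}\le a/2$. So $A_1\in H$ and $Y\setminus A_1\notin\cW$ with probability at least $a/2$. Hence $\PP(\cG)\ge\frac a2e^{-2s/q}$, which suffices if $a\ge s^{-3}$. Suppose that $a<s^{-3}$, and note that $a>0$ by (c). Each $z\in L$ then fails to form an edge with a random $(k-1)$-set with probability at most $N\EE\phi\le4sa\le\sqrt a$. A poor vertex has more than $N/2$ non-neighbors. By Lemma \ref{holder}, some vertex is poor with probability at most $N2^Na^{N/8}$, which is less than $\frac a2e^{-2s/q}$.

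\medskip\noindent\emph{Step 4: the case $m\ge2$.}
Now $a\ge m/(8s)$ by (c). Split the sets $B_i$ as evenly as possible into $2m$ groups. Form $m$ \emph{clusters}, each consisting of one set $A_j$ and two groups. Consider one cluster. Let $A$ be its $k$-set, let $W$ and $W'$ be the unions of its two groups, and put $P'=A\cup W'$ and $P=W\cup P'$. Then
$$\frac{ks}{3m}\le|P'|\le\frac{|Y|}2,\qquad|W|\ge\frac{|P|}4 .$$
Let $\cW$ and $\cW'$ be the families that Lemma \ref{partition} gives for the two groups. Each group has at least $1/(3\theta)$ members. So (b) and (c) give $\Delta(\cW)=O(\zeta)$ and $\EE\cW'\le8C_0qa(3\theta q)^c\le\zeta a$.

Call a value of $P'$ \emph{fine} if $\PP(A\in H,\ W'\notin\cW'\mid P')\ge a/4$. We claim that
\begin{equation}\label{fine}
\PP(P'\text{ is not fine})=O(\zeta^{1/4}).
\end{equation}
Let $\alpha_1$ be the first level of $\alpha$, so that $\|\alpha_1\|_2^2\le a\le2\zeta$. By \eqref{norm}, \eqref{bounds}, (c) and Lemma \ref{fourth}(i), we have $\|\alpha_1\|_4^4=O(\zeta a)$. H\"older's inequality gives
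$$\|\alpha_1\|_2^2=\EE(\alpha_1\alpha)\le\|\alpha_1\|_4\,a^{3/4}=O(\zeta^{1/4}a).$$
Since $\rho:=k/|P'|\le24a$, the contraction property yields
$$\Var\alpha[P']\le\rho\|\alpha_1\|_2^2+\rho^2a=O(\zeta^{1/4}a^2).$$
So $\alpha[P']\ge a/2$ except with probability $O(\zeta^{1/4})$. By Markov's inequality, $\PP(W'\in\cW'\mid P')\le a/4$ except with probability $4\zeta$. This proves \eqref{fine}.

Let $\cE$ be the event that $W\in\cW$ or $P'$ is not fine. Call a value of $P$ \emph{bad} if $\PP(\cE\mid P)>7/8$. If $P$ is bad and contains $v$, then $\PP(\cE,\ v\in W\mid P)\ge1/4-1/8$. Therefore, for every $v\in Y$,
$$\PP(P\text{ is bad}\mid v\in P)\le8\,\PP(\cE\mid v\in W)\le8\Delta(\cW)+16\,\PP(P'\text{ is not fine})=O(\zeta^{1/4}).$$
Here we used that, given $v\in W$, the set $P'$ is a random subset of $Y-v$ of size at most $|Y|/2$. By averaging, the density of the bad values is also $O(\zeta^{1/4})$.

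Apply Lemma \ref{partition} once more, to the $m$ clusters and with $1$ in place of $q$. With probability at least $4^{-m}$, no cluster is bad. Given such clusters, each of them independently has $A\in H$, $W\notin\cW$ and $W'\notin\cW'$ with probability at least $\frac18\cdot\frac a4$. Given this, all the $B_i$ avoid $\cB$ with probability at least $4^{-s/q-2m}$. Altogether,
$$\PP(\cG)\ge\Big(\frac a{2^{11}}\Big)^m4^{-s/q}\ge\Big(\frac m{2^{14}s}\Big)^m4^{-s/q}\ge e^{-3s/q},$$
because $m\le\theta s$ and $\theta\ll1/q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The space construction gives $g_d(k,n)+1\le f_d(k,n)\le m_d(k,n)$. For the upper bound, note that $d/k\le(1-1/k)^{k-d}<1/2$. Let $\theta$ be the minimum of $\eps/2$ and the constant in Proposition \ref{near}. There is $k_0=k_0(\eps)$ such that for $k,s\ge k_0$ we have $e^{-(1-d/k)}\le\frac12-\theta$ and Propositions \ref{far} and \ref{near} both apply. Together they show that $\delta_d(H)>g_d(k,n)$ forces a perfect matching. The finitely many pairs $(k,d)$ with $k<k_0$ are covered by Theorem \ref{fixed}, after increasing $C$.
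\end{proof}

\begin{proof}[Proof of Corollary \ref{uniform}]
Formula \eqref{asym} is known for each fixed $k$, so we may assume that $k$ is large. The lower bound follows from the two constructions. For the upper bound, fix $0<\eps<1/10$. Let $d'\le d$ be the largest positive integer with $(1-1/k)^{k-d'}\le\frac12-\eps$. It exists, as $(1-1/k)^{k-1}\to1/e$. By Theorem \ref{main} and \eqref{space}, the normalized threshold for $d'$ is $1-(1-1/k)^{k-d'}+O(1/k+k/n)$. If $d'=d$ we are done. Otherwise this quantity is at most $\frac12+\eps+O(1/k+k/n)$, by the maximality of $d'$. Since the normalized minimum $d'$-degree is at least the normalized minimum $d$-degree, the result follows.
\end{proof}

\section{An application to the conjecture of Erd\H{o}s}\label{sec:app}

In \cite{AFHRRS}, bounds for the problem of Erd\H{o}s were used to obtain degree thresholds. Here we argue in the opposite direction. A $k$-graph on $[n]$ is \emph{shifted} if replacing a vertex of an edge by a smaller vertex outside that edge always gives an edge. For every $k$-graph there is a shifted one with the same number of edges and no larger matching number \cite{F87}.

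\begin{proof}[Proof of Theorem \ref{emc}]
Let $s_0$ be the constant $C$ of Theorem \ref{main} for $\eps=1/18$, and fix $s\ge s_0$. The $k$-sets meeting a fixed $(s-1)$-set give the lower bound. Let $F$ be a shifted $k$-graph on $[n]$ with $\nu(F)<s$. We prove that $|F|\le\binom nk-\binom{n-s+1}k$ by induction on $k$ and $n$. The case $k=1$ is trivial, so let $k\ge2$.

Suppose first that $n=(k+1)s-1$. Let $H$ consist of the $(k+1)$-subsets of $[n+1]$ whose $k$ smallest elements form an edge of $F$. Then $H$ is shifted, so its minimum vertex degree is attained at $n+1$ and equals $|F|$. A perfect matching in $H$ would give $s$ disjoint edges of $F$. Since $(1-\frac1{k+1})^k\le\frac49$, Theorem \ref{main} with $d=1$ gives
$$|F|\le g_1(k+1,n+1)=\binom nk-\binom{n-s+1}k .$$

Now let $n\ge(k+1)s$. The link of the vertex $n$ has no $s$ disjoint edges. Otherwise we could extend them by $s$ distinct unused vertices, and since $F$ is shifted we would get $\nu(F)\ge s$. Applying the induction hypothesis to $F-n$ and to this link, we obtain
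$$|F|\le\binom{n-1}k-\binom{n-s}k+\binom{n-1}{k-1}-\binom{n-s}{k-1}=\binom nk-\binom{n-s+1}k.\qedhere$$
\end{proof}

Theorem \ref{emc} also applies to the storage allocation problem discussed in \cite{AFHRRS}. There an integer budget $T$ is divided among $n$ nodes, and one maximizes the number of $r$-sets of nodes that together hold at least $1$. At most $T$ such sets can be pairwise disjoint. So if $T\ge s_0$ and $n\ge(r+1)(T+1)-1$, then placing one unit on each of $T$ nodes is exactly optimal, for every $r$.

\section{Concluding Remarks}

\begin{itemize}
\item When $d/k$ is close to $1-\ln2$ or larger, we have determined $m_d(k,n)$ in the range $n\ge Ck$ only asymptotically. It is natural to ask whether the exact result of \cite{TZ,HLWY} also holds in a linear range when the parity construction is the better one.

\item Our constants $C$ and $s_0$ are not explicit, because Proposition \ref{partite} is proved by a limiting argument. For the Manickam--Mikl\'os--Singhi conjecture, which concerns the threshold $f_0(k,n)$, the first linear bound \cite{Pok} was $n\ge10^{46}k$, and the conjectured range $n\ge4k$ has now been reached \cite{WL}. It would be interesting to know whether a small constant suffices in Theorem \ref{main} for $d=1$.

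\item By Theorem \ref{emc} and \cite{CSW}, the conjecture of Erd\H{o}s for $s\ge s_0$ can fail only when $ks\le n<(k+1)s-1$ and $s<s_0(k)$. The two conjectured extremal hypergraphs change places inside this interval. Treating it by our method would require a version of Lemma \ref{structure} that also detects the clique.
\end{itemize}

\end{document}
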